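\documentclass[10pt]{amsart}
\usepackage{amssymb,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
\newtheorem{coro}[lm]{Corollary}
\newtheorem{teo}[lm]{Theorem}
\theoremstyle{definition}
\newtheorem{oss}[lm]{Remark}
\newtheorem{defi}[lm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}

\title[Maximal Sobolev regularity]{Maximal Sobolev regularity\\ for the fractional $p$-Laplace equation\\ in the superquadratic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p>2$ and $0<s<1$, we determine exactly which functions of locally finite energy have their fractional $p$-Laplacian in $L^2_{loc}$. If $sp<p-1$, the condition is $u\in W^{sp/(p-1),\,2p-2}_{loc}$. If $sp>p-1$, it is $|\nabla u|^{p-2}\nabla u\in W^{sp-p+1,\,2}_{loc}$. Both come from a characterization by a nonlinear square function, which also covers $sp=p-1$. The corresponding result in $L^q$ holds for every $1<q<\infty$ when $sp\le p-1$, and for $1<q<1+1/(sp-p+1)$ otherwise. We also obtain the limiting differentiability of solutions with measure data.
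\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim of the paper}
Let $p>2$ and let $u$ be a weak solution of $-\Delta_pu=f$ in an open set $\Omega\subset\R^N$. The second derivatives of $u$ are best measured through a nonlinear function of the gradient. For $f=0$, Uhlenbeck \cite{Uh} showed that $|\nabla u|^{(p-2)/2}\nabla u\in W^{1,2}_{loc}(\Omega)$. For square integrable data there is an exact result, due to Cianchi and Maz'ya \cite{CM}:
\begin{equation}\label{classic}
\Delta_pu\in L^2_{loc}(\Omega)\qquad\Longleftrightarrow\qquad|\nabla u|^{p-2}\nabla u\in W^{1,2}_{loc}(\Omega).
\end{equation}
If $f$ is only a measure, Avelin, Kuusi and Mingione \cite{AKM} proved that $|\nabla u|^{p-2}\nabla u\in W^{\tau,1}_{loc}(\Omega)$ for every $\tau<1$.

Our aim is to find the counterparts of these facts for the {\it fractional $p$-Laplace equation}
\begin{equation}\label{eq}
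(-\Delta_p)^su=f,\qquad0<s<1.
\end{equation}
Brasco and Lindgren \cite{BL} proved that solutions of \eqref{eq} gain derivatives on the Sobolev scale when $f\in W^{s,p'}_{loc}$. They observed that this hypothesis is stronger than necessary, and that there should be a version for measures. Many sufficient conditions have been found since then, and we review them in Subsection \ref{sec:comments}. To our knowledge, none of them is also necessary.

Here we give a necessary and sufficient condition for $(-\Delta_p)^su$ to be in $L^q_{loc}$, and we treat measure data as a limiting case. For $s$ close to $1$ the condition involves the same vector field as \eqref{classic}, although no gradient appears in the equation.

\subsection{Some definitions}
Throughout the paper $N\ge1$, $p>2$, $0<s<1$ and
\[
\kappa:=sp-p+1<1,\qquad K(h):=|h|^{-N-sp},\qquad J(t):=|t|^{p-2}t.
\]
We use $J$ both for numbers and for vectors.

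\begin{defi}[The operator]
We write $u\in L^{p-1}_{sp}$ if $\int_{\R^N}|u|^{p-1}(1+|x|)^{-N-sp}\,dx<\infty$, and we set $\mathcal X(\Omega):=W^{s,p}_{loc}(\Omega)\cap L^{p-1}_{sp}$. For $u\in\mathcal X(\Omega)$, the distribution $f=(-\Delta_p)^su$ is given by
\[
\langle f,\varphi\rangle=\int_{\R^N}\int_{\R^N}J(u(x)-u(y))\,(\varphi(x)-\varphi(y))\,K(x-y)\,dx\,dy.
\]
The formula makes sense for every $\varphi\in W^{s,p}(\R^N)$ with compact support in $\Omega$.
\end{defi}

\begin{defi}[Excess and square function]
For $m\ge1$ and $\xi\in\R^N$ we set
\[
E_m(z,r;\xi):=\frac1{r^{sp}}\left(\fint_{B_r(z)}\fint_{B_r(z)}\big|J(u(x)-u(y))-J(\xi\cdot(x-y))\big|^m\,dx\,dy\right)^{\frac1m}.
\]
The set of admissible slopes is $\Xi:=\R^N$ if $\kappa\ge0$ and $\Xi:=\{0\}$ if $\kappa<0$. The {\it excess} is
\[
E_m(z,r):=\min_{\xi\in\Xi}E_m(z,r;\xi).
\]
We omit the index when $m=1$. The {\it square function} of $u$ is
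\[
\mathcal Gu(z):=\left(\int_0^1E(z,r)^2\,\frac{dr}r\right)^{\frac12}.
\]
\end{defi}

We denote by $F^\gamma_{P,\Theta}$ and $B^\gamma_{P,\Theta}$ the Triebel--Lizorkin and Besov spaces. Recall that $F^\gamma_{P,2}=H^{\gamma,P}$ is the space of Bessel potentials, and that $F^\gamma_{P,P}=W^{\gamma,P}$ if $\gamma$ is not an integer.

\subsection{Main results}
\begin{teo}[Maximal regularity]\label{teo:main}
Let $1<q<\infty$ satisfy
\begin{equation}\label{range}
(q-1)\,\kappa<1.
\end{equation}
Then for every $u\in\mathcal X(\Omega)$
\begin{equation}\label{iff}
(-\Delta_p)^su\in L^q_{loc}(\Omega)\qquad\Longleftrightarrow\qquad\mathcal Gu\in L^q_{loc}(\Omega).
\end{equation}
These conditions imply
\begin{equation}\label{TL}
u\in F^{\frac{sp}{p-1}}_{q(p-1),\,2(p-1)}\quad\mbox{locally in }\Omega.
\end{equation}
Moreover:
\begin{itemize}
\item[{\it i)}] if $\boxed{sp<p-1}$ they are equivalent to \eqref{TL};
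\item[{\it ii)}] if $\boxed{sp>p-1}$ they are equivalent to
\[
u\in W^{1,p-1}_{loc}(\Omega)\qquad\mbox{and}\qquad|\nabla u|^{p-2}\nabla u\in H^{\kappa,q}_{loc}(\Omega).
\]
\end{itemize}
Finally, if $B_1\Subset\Omega$ and $1<m\le p'$, then
\begin{equation}\label{estimate}
\|\mathcal Gu\|_{L^q(B_{1/2})}\le C\,\Big(\|(-\Delta_p)^su\|_{L^q(B_1)}+\mathcal N(u)\Big),
\end{equation}
where $C=C(N,s,p,q,m)$ and
\[
\mathcal N(u):=\big\||u|^{p-1}\big\|_{L^m(B_1)}+\int_{\R^N}\frac{|u|^{p-1}}{(1+|x|)^{N+sp}}\,dx.
\]
\end{teo}

Condition \eqref{range} is no restriction when $sp\le p-1$, and it always allows $1<q\le2$. The choice $q=2$ gives the analogue of \eqref{classic}, in which only Gagliardo seminorms appear.

\begin{coro}[Square integrable data]\label{coro:L2}
Let $u\in\mathcal X(\Omega)$ and $sp\ne p-1$. Then
\[
(-\Delta_p)^su\in L^2_{loc}(\Omega)\quad\Longleftrightarrow\quad
\begin{cases}
u\in W^{\frac{sp}{p-1},\,2p-2}_{loc}(\Omega),&\mbox{if }sp<p-1,\\[1mm]
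|\nabla u|^{p-2}\nabla u\in W^{sp-p+1,\,2}_{loc}(\Omega),&\mbox{if }sp>p-1.
\end{cases}
\]
\end{coro}

Our estimates do not involve the energy of $u$, so they pass to very weak solutions. The next result applies to the solutions obtained as limits of approximations that are constructed in \cite{KMS}.

\begin{teo}[Measure data]\label{teo:measure}
Let $u$ be the almost everywhere limit of a sequence $u_j\in\mathcal X(\Omega)$, bounded in $L^{p-1}_{sp}$ and in $L^{m(p-1)}_{loc}(\Omega)$ for some $m>1$. Suppose that the $(-\Delta_p)^su_j$ are measures, with locally uniformly bounded total variations. Then
\begin{equation}\label{L1}
\sup_{0<r<1}\int_{\Omega'}E(z,r)\,dz<\infty\qquad\mbox{for every }\Omega'\Subset\Omega.
\end{equation}
Consequently $u\in B^{sp/(p-1)}_{p-1,\infty}$ locally in $\Omega$. If $sp>p-1$, then also $u\in W^{1,p-1}_{loc}(\Omega)$ and $|\nabla u|^{p-2}\nabla u\in B^{sp-p+1}_{1,\infty}$ locally in $\Omega$.
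\end{teo}

\begin{oss}[Sharpness]
Theorem \ref{teo:main} is an equivalence, so its conclusion cannot be improved. As for Theorem \ref{teo:measure}, let $sp<N$ and take a Dirac mass, approximated by nonnegative data. The lower potential bound of \cite[Theorem 1.3]{KMS} gives $u\ge c\,|x|^{(sp-N)/(p-1)}$ near the pole. By the Sobolev embedding, $u$ is then not locally in $B^{sp/(p-1)}_{p-1,p-1}$. For $\kappa>0$ it follows that $|\nabla u|^{p-2}\nabla u\notin W^{\kappa,1}_{loc}$.
\end{oss}

\subsection{Comments}\label{sec:comments}
\begin{itemize}
\item ({\it About the proof\,}) The usual route to such estimates is a decay of the excess at {\it every} point, inherited from the homogeneous equation. For the $p$-Laplacian in the plane this was carried out by Balci, Diening and Weimar \cite{BDW}. Here it would require H\"older regularity of order larger than $sp/(p-1)$, which is not known in general when $sp>p-1$. We show that a decay {\it on average over the centers} is enough. This weaker decay follows from one difference quotient estimate of the kind used in \cite{BL}, combined with the H\"older estimate of \cite{BLS}.

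Two more points are needed to reach the endpoint. First, the order $sp/(p-1)$ is exactly the one at which the nonlocal tail diverges. We therefore test only with functions of zero mean, so that the equation is read modulo constants, as in \cite{DSV} for $p=2$. Second, we measure $f$ at each scale in a norm so weak that its values are square summable over the scales.

Several tools come from the local theory. These are the shifted functions of \cite{DE}, the bounded test functions of \cite{KM}, and the alternative between degenerate and nondegenerate balls, used in \cite{KuM,AKM} to obtain estimates that are linear in $f$.

\item ({\it Previous results\,}) With no differentiability at infinity and $f\in W^{s,p'}_{loc}$, the result of \cite{BL} gives $u\in W^{\tau,p}_{loc}$ for $\tau<sp/(p-1)$ if $\kappa\le0$, and for $\tau<1+\kappa/p$ if $\kappa>0$. Diening, Kim, Lee and Nowak \cite{DKLN} sharpened this and weakened the assumption on $f$, working with Nikol'skii-type spaces of integrability $p$. For smoother data, and for $f=0$, one can go beyond the order $sp/(p-1)$, see \cite{BDLMS,DKLN}. We do not consider that question.

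For $f\in L^q$, Diening and Nowak \cite{DN} proved Calder\'on--Zygmund estimates of orders below $\min\{1,sp/(p-1)\}$; see \cite{SS} for $p<2$. B\"ogelein, Duzaar, Liao and Moring \cite{BDLM} found the sharp integrability of $\nabla u$ when $\kappa>0$, together with some fractional differentiability. In the range \eqref{range}, Theorem \ref{teo:main} and the Sobolev embedding give back $|\nabla u|^{p-1}\in L^{Nq/(N-\kappa q)}_{loc}$ for $\kappa q<N$.

On the H\"older scale we mention \cite{DKP,BLS,BT,Xi}, the $C^{1,\alpha}$ theorem of Giovagnoli, Jesus and Silvestre \cite{GJS}, and the gradient estimates of \cite{LZ}. Among the nonlinear results just listed, our proofs use only \cite{BLS}.

\item ({\it What remains open\,}) For $sp>p-1$ we do not know whether \eqref{range} can be removed. If it could, bounded data would give $u\in C^\gamma_{loc}$ for every $\gamma<sp/(p-1)$. This is a fractional form of the $C^{p'}$ conjecture. For $s=1$ that conjecture is known in the plane \cite{ATU} and for $p$ close to $2$ \cite{LL}, but not in general. Also, unlike in \cite{BL}, our constants come from compactness, and we make no claim about their behaviour as $s\nearrow1$.
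\end{itemize}

\subsection{Plan of the paper}
Section \ref{sec:prel} collects the elementary properties of the excess and the known results that we use. Section \ref{sec:basic} contains the analysis of the equation, and ends with the decay estimate of Proposition \ref{prop:decay}. The two theorems are proved in Section \ref{sec:proof}. An inequality of Whitney type is proved in Appendix \ref{sec:whitney}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
Constants $C,c>0$ depend on $N,s,p,m$, unless we say otherwise. We write $X\simeq Y$ if $cY\le X\le CY$. The mean of $v$ on a ball $B$ is $v_B$. For pairs $(x,y)$ we write
\[
\delta v=v(x)-v(y),\qquad U=J(\delta u),\qquad U_\xi=J(\xi\cdot(x-y)),\qquad K=K(x-y),
\]
and $\iint_B$ is the integral over $B\times B$. We let $\mathcal M$ be the Hardy--Littlewood maximal operator and $\mathcal M_bv=(\mathcal M|v|^b)^{1/b}$. We fix the exponent
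\[
\nu:=\tfrac14\min\{s,\,p-2,\,1-\kappa\}.
\]
For $\lambda,t\ge0$ let $g_\lambda(t):=(\lambda+t)^{p-2}\,t$. This function is increasing in both variables and convex in $t$. It satisfies
\begin{equation}\label{g}
g_{R\lambda}(Rt)=R^{p-1}g_\lambda(t)\quad(R>0),\qquad R\,g_\lambda(t)\le g_\lambda(Rt)\le R^{p-1}g_\lambda(t)\quad(R\ge1).
\end{equation}
For numbers or vectors $X,Y$ we have the standard relations
\begin{equation}\label{J}
|J(X+Y)-J(X)|\simeq g_{|X|}(|Y|)\simeq|X|^{p-2}|Y|+|Y|^{p-1}.
\end{equation}

\subsection{The excess}
\begin{lm}\label{lm:excess}
Let $m\ge1$, $B=B_r(z)$, $\xi,\xi'\in\R^N$ and $w(x)=u(x)-\xi\cdot x$.
\begin{itemize}
\item[{\it a)}] If $B_\rho(z')\subset B$, then $E_m(z',\rho;\xi)\le(r/\rho)^{2N+sp}E_m(z,r;\xi)$.
\item[{\it b)}] $|E_m(z,r;\xi)-E_m(z,r;\xi')|\le C\,r^{-\kappa}|J(\xi)-J(\xi')|\le C\,\big(E(z,r;\xi)+E(z,r;\xi')\big)$.
\item[{\it c)}] $\displaystyle\big(r^{sp}E_m(z,r;\xi)\big)^m\simeq\fint_Bg_{r|\xi|}(|w-w_B|)^m\simeq\inf_{t\in\R}\fint_Bg_{r|\xi|}(|w-t|)^m$.
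\end{itemize}
\end{lm}

\begin{proof}
Item {\it a)} is clear. There is $c_N>0$ such that
\begin{equation}\label{slab}
|\{x\in B:|e\cdot x-t|\le c_Nr\}|\le|B|/8\qquad\mbox{for }|e|=1,\ t\in\R.
\end{equation}
By \eqref{J} we have $|U_\xi-U_{\xi'}|\le Cr^{p-1}|J(\xi)-J(\xi')|$ on $B\times B$. The reverse inequality holds where $|\zeta\cdot(x-y)|\ge c_Nr|\zeta|$ for both $\zeta=\xi$ and $\zeta=\xi-\xi'$, hence for at least half of the pairs. This gives {\it b)}.

Next, $|U-U_\xi|\simeq g_{|\xi\cdot(x-y)|}(|\delta w|)$. This bounds the first quantity in {\it c)} by the third. Conversely, given $x,y\in B$, at least half of the points $y'\in B$ satisfy $|\xi\cdot(x-y')|\ge c_Nr|\xi|$ and $|\xi\cdot(y-y')|\ge c_Nr|\xi|$. For these points
\[
g_{r|\xi|}(|w(x)-w(y)|)\le C\,|U-U_\xi|(x,y')+C\,|U-U_\xi|(y,y').
\]
We raise this to the power $m$, average in $y',y,x$ and use Jensen's inequality.
\end{proof}

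\begin{defi}
Let $M>0$ and $\xi\in\Xi$. We say that $u$ is {\it $(M,\xi)$-controlled} in $B_r(z)$ if
\[
E_m(z,r;\xi)\le M\qquad\mbox{and}\qquad E(z,\rho;\xi)\le(\rho/r)^\nu M\quad\mbox{for every }\rho\ge r.
\]
\end{defi}

\begin{lm}\label{lm:control}
Let $\xi\in\Xi$ realize $E_m(z,r)$. Then $u$ is $(M,\xi)$-controlled in $B_r(z)$ for every positive
\[
M\ge C\,\Big(E_m(z,r)+\sum_{i\ge1}2^{-i\nu}E(z,2^ir)\Big).
\]
\end{lm}

\begin{proof}
By Lemma \ref{lm:excess} {\it a)} it is enough to consider $\rho=2^jr$. There is nothing to prove if $\kappa<0$. Otherwise, let $M_0$ be the quantity in brackets, let $\xi_0=\xi$, and let $\xi_i$ realize $E(z,2^ir)$. Items {\it a)} and {\it b)} give $|J(\xi_i)-J(\xi_{i-1})|\le C(2^ir)^\kappa2^{i\nu}M_0$. As $\kappa+\nu>0$, summation gives $|J(\xi_j)-J(\xi)|\le C\rho^\kappa2^{j\nu}M_0$. We conclude by {\it b)}.
\end{proof}

The function $U_\xi$ is invariant under simultaneous translations of $x$ and $y$. The next lemma is a quantitative converse. Its proof is in Appendix \ref{sec:whitney}.

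\begin{lm}\label{lm:whitney}
For every $m\ge1$,
\[
\min_{\xi\in\R^N}\big(r^{sp}E_m(z,r;\xi)\big)^m\le C\fint_{B_r}\fint_{B_{2r}(z)}\fint_{B_{2r}(z)}|U(x+h,y+h)-U(x,y)|^m\,dx\,dy\,dh.
\]
\end{lm}

\subsection{Square functions}
We fix a real radial $\phi\in C_0^\infty(B_{1/2})$ with $\int\phi=0$ and $\int_0^\infty|\widehat\phi(r\zeta)|^2\,dr/r=1$ for $\zeta\ne0$, and we set $\phi_r=r^{-N}\phi(\cdot/r)$. For $1<q<\infty$ we use the following classical facts, see \cite{FS,FJW}:
\begin{itemize}
\item Calder\'on's formula $v=\int_0^\infty v*\phi_r*\phi_r\,dr/r$;
\item the Littlewood--Paley inequality $\|(\int_0^\infty|v*\phi_r|^2\,dr/r)^{1/2}\|_{L^q}\le C_q\|v\|_{L^q}$;
\item the Fefferman--Stein inequality: if $1\le b<\min\{2,q\}$, then $\mathcal M_b$ is bounded on $L^q(\ell^2)$ and on $L^q(L^2(dr/r))$.
\end{itemize}

We also need the description of function spaces by oscillations, see \cite{Do} and \cite[Sections 3.5.1 and 5.2.1]{Tr}. Given $\gamma>0$, let
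\[
\osc_bv(z,r):=\inf_\pi\Big(\fint_{B_r(z)}|v-\pi|^b\Big)^{1/b},
\]
where $\pi$ ranges over the polynomials of degree at most $\gamma$.

\begin{teo}\label{teo:osc}
Let $1\le b\le P<\infty$, $b\le\Theta<\infty$ and $v\in L^b_{loc}(\Omega)$. Then $v$ is locally in $F^\gamma_{P,\Theta}$, respectively in $B^\gamma_{P,\infty}$, if and only if for every $\Omega'\Subset\Omega$ and small $r_0>0$
\[
\left\|\Big(\int_0^{r_0}\big(r^{-\gamma}\osc_bv(\cdot,r)\big)^\Theta\,\frac{dr}r\Big)^{\frac1\Theta}\right\|_{L^P(\Omega')}<\infty,\quad\mbox{respectively}\quad\sup_{r<r_0}r^{-\gamma}\|\osc_bv(\cdot,r)\|_{L^P(\Omega')}<\infty.
\]
\end{teo}

To measure the right-hand side, we set
\[
\|\varphi\|_*:=\|\varphi\|_{L^\infty}+\sup_{h\ne0}|h|^{-s/2}\,\|\varphi(\cdot+h)-\varphi\|_{L^1},
\]
and for a distribution $f$ on $B_r(z)$
\[
\mathcal D(z,r):=\sup\left\{r^{-N}\Big|\Big\langle f,\varphi\Big(\frac{\cdot-z}r\Big)\Big\rangle\Big|\ :\ \varphi\in C_0^\infty(B_1),\ \int\varphi=0,\ \|\varphi\|_*\le1\right\}.
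\]
A change of variables shows that
\begin{equation}\label{Dmon}
\mathcal D(z',\rho)\le(r/\rho)^N\,\mathcal D(z,r)\qquad\mbox{if }B_\rho(z')\subset B_r(z).
\end{equation}

\begin{lm}\label{lm:D}
If $1<q<\infty$, then $\big\|\big(\sum_{n\in\mathbb Z}\mathcal D(\cdot,2^{-n})^2\big)^{1/2}\big\|_{L^q(\R^N)}\le C_q\|f\|_{L^q(\R^N)}$.
\end{lm}

\begin{proof}
Fix $1<b<\min\{2,q\}$. Let $\widetilde\varphi=\varphi((\cdot-z)/r)$, with $\varphi$ as in the definition of $\mathcal D$. Then
\[
\int f\,\widetilde\varphi=\int_0^\infty\int(f*\phi_\rho)\,(\widetilde\varphi*\phi_\rho)\,dx\,\frac{d\rho}\rho.
\]
For $\rho\ge r$ we have $|\widetilde\varphi*\phi_\rho|\le C(r/\rho)^{N+1}1_{B_{2\rho}(z)}$, because $\int\varphi=0$. For $\rho\le r$ we have $|\widetilde\varphi*\phi_\rho|\le C1_{B_{2r}(z)}$ and $\|\widetilde\varphi*\phi_\rho\|_{L^1}\le Cr^N(\rho/r)^{s/2}$, because $\int\phi=0$. By H\"older's inequality,
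\[
\mathcal D(z,r)\le C\int_0^\infty\min\Big\{\frac r\rho,\frac\rho r\Big\}^{\frac s{2b'}}\mathcal M_b(f*\phi_\rho)(z)\,\frac{d\rho}\rho.
\]
Thus $\sum_n\mathcal D(z,2^{-n})^2\le C_b\int_0^\infty\mathcal M_b(f*\phi_\rho)(z)^2\,d\rho/\rho$. We conclude by the Fefferman--Stein and Littlewood--Paley inequalities.
\end{proof}

\subsection{Two H\"older estimates}
The first item below is contained in \cite[Theorem 1.4]{BLS}, and the second in \cite[Theorem 1.1]{RS}.

\begin{teo}\label{teo:holder}
Let $B'\Subset B$ be balls and $v\in L^\infty(\R^N)$.
\begin{itemize}
\item[{\it i)}] If $v\in W^{s,p}(B)$ and $(-\Delta_p)^sv=f\in L^\infty(B)$, then $v\in C^\gamma(B')$ for every $\gamma<\min\{1,sp/(p-1)\}$. Its norm is bounded in terms of $\|v\|_{L^\infty(\R^N)}$, $\|f\|_{L^\infty(B)}$, $\gamma$ and the balls.
\item[{\it ii)}] Let $\kappa\ge0$ and $|e|=1$. Let $\mathcal L$ be the linear stable operator with kernel $|e\cdot h|^{p-2}K(h)$, which has order $1+\kappa$. If $\mathcal Lv=f$ weakly in $B$, then, with constants depending also on the balls,
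\[
\|v\|_{C^\nu(B')}\le C\big(\|v\|_{L^\infty(\R^N)}+\|f\|_{L^\infty(B)}\big),\qquad\|v\|_{C^{1,\kappa+\nu}(B')}\le C\big(\|v\|_{C^\nu(\R^N)}+\|f\|_{C^\nu(B)}\big).
\]
\end{itemize}
\end{teo}

\section{Basic estimates}\label{sec:basic}

In this section $u\in\mathcal X(\Omega)$ is $(M,\xi)$-controlled in a ball $B_r(z)\Subset\Omega$, and $f=(-\Delta_p)^su$.

\subsection{The equation modulo constants}
Choose $d>0$ such that $g_{r|\xi|}(d)=r^{sp}M$. Replace $u$ by $u(z+r\,\cdot)/d$ and $\xi$ by $r\xi/d$. This multiplies $E_m$, $\mathcal D$ and $M$ by the same factor $r^{sp}d^{1-p}$, and it preserves the quotient $|\xi|^{p-1}/(r^\kappa M)$. After subtracting a constant from $u$, we are in the following situation:
\[
B_r(z)=B_1,\qquad\lambda:=|\xi|,\qquad M=(1+\lambda)^{p-2},\qquad w:=u-\xi\cdot x\ \mbox{ has zero mean on }B_1.
\]
We then say that $u$ is {\it normalized}, and we set
\[
g:=\frac{g_\lambda}M,\qquad A(h,t):=\frac{J(\xi\cdot h+t)-J(\xi\cdot h)}M,\qquad\eps:=\frac{\mathcal D(0,1)}M.
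\]
Note that $g(t)\le t$ for $t\le1$, and $t\le g(t)\le t^{p-1}$ for $t\ge1$. Lemma \ref{lm:excess} {\it c)} gives
\begin{equation}\label{gm}
\int_{B_1}g(1+|w|)^m\le C.
\end{equation}
For $\varrho\in\{1/2,1\}$, $|x|\le3\varrho/4$ and $t\in\R$, we define
\[
T_\varrho(x,t):=2\int_{\R^N\setminus B_\varrho}\Big[A(x-y,t-w(y))\,K(x-y)-A(-y,-w(y))\,K(y)\Big]\,dy.
\]

\begin{lm}\label{lm:tail}
Let $u$ be normalized, with any $m\ge1$. Then $T_\varrho$ is well defined, and for $\tau=1+|t|$
\[
|T_\varrho(x,t)|+[T_\varrho(\cdot,t)]_{C^\nu}\le Cg(\tau),\qquad0\le\partial_tT_\varrho\le C\,\frac{g(\tau)}\tau,\qquad|\nabla_xT_\varrho|\le C(1+\lambda)\,g(\tau).
\]
For every bounded $\varphi\in W^{s,p}(\R^N)$ with zero mean and support in $B_{3\varrho/4}$,
\begin{equation}\label{weak}
\iint_{B_\varrho}A(x-y,\delta w)\,\delta\varphi\,K+\int T_\varrho(x,w)\,\varphi=\frac{\langle f,\varphi\rangle}M,\qquad\mbox{and}\qquad\frac{|\langle f,\varphi\rangle|}M\le\eps\,\|\varphi\|_*.
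\end{equation}
\end{lm}

\begin{proof}
Either $\lambda=0$ or $sp\ge p-1$. In both cases \eqref{g} gives
\begin{equation}\label{gR}
g_{R\rho\lambda}(R^st)\le R^{sp}g_{\rho\lambda}(t)\qquad\mbox{for }R\ge1,\ \rho>0.
\end{equation}
Let $R=2^j\ge1$. For dyadic $1\le\rho\le R$, Lemma \ref{lm:excess} {\it c)} and \eqref{gR} yield
\[
\fint_{B_\rho}g_{R\lambda}(|w-w_{B_\rho}|)\le CMR^{sp+\nu}.
\]
By Jensen's inequality, $g_{R\lambda}(|w_{B_\rho}-w_{B_{\rho/2}}|)$ has the same bound. Now $w$ is the sum of $w-w_{B_R}$ and of $j$ such differences of means, and $(j+1)^{p-1}\le CR^\nu$. Hence $\fint_{B_R}g_{R\lambda}(|w|)\le CMR^{sp+2\nu}$. Using \eqref{gR} again, we see that
\[
H(y):=\frac{g_{R\lambda}(R^s\tau+|w(y)|)}{M\,R^{N+sp}}\qquad\mbox{satisfies}\qquad\int_{B_R}H\le CR^{2\nu}g(\tau).
\]
Let $\max\{\varrho,R/2\}\le|y|\le R$, so that $|x-y|\simeq R$, and put $I(x,t)=A(x-y,t-w(y))K(x-y)$. We use the formula
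\[
A(h,t)=\frac{p-1}M\int_0^t|\xi\cdot h+t'|^{p-2}\,dt'
\]
and the inequality $\big||X|^{p-2}-|Y|^{p-2}\big|\le C|X-Y|^{4\nu}(|X|+|Y|)^{p-2-4\nu}$. They give
\[
0\le\partial_tI\le\frac{CH}{R^s\tau},\qquad|\nabla_xI|\le\frac{C(1+\lambda)H}{R^s},\qquad|I(x,t)-I(x',t)|\le C\,\frac{|x-x'|^{4\nu}}{R^{4\nu}}\,H.
\]
We integrate in $y$ and sum over $R$, recalling that $s\ge4\nu$. Since $T_\varrho(0,0)=0$ and $g(\tau)/\tau$ is nondecreasing, the bounds on $T_\varrho$ follow.

If $\xi\ne0$, the oddness of $J(\xi\cdot h)K(h)$ gives $\iint_{B_R}U_\xi\,\delta\varphi\,K=O(R^{-1-\kappa})$ as $R\to\infty$. Thus $\langle f,\varphi\rangle/M$ is the limit of $\iint_{B_R}A(x-y,\delta w)\,\delta\varphi\,K$. The term subtracted in $T_\varrho$ does not depend on $x$, and $\varphi$ has zero mean, so the identity in \eqref{weak} follows. The inequality follows by mollifying $\varphi$.
\end{proof}

\subsection{Caccioppoli-type inequality}
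The equation \eqref{weak} has two phases. For $P\in\{2,p\}$ we set
\[
\alpha_p=\frac1M,\quad K_p=K,\quad s_p=s;\qquad\alpha_2=\frac{\lambda^{p-2}}M,\quad K_2(h)=\Big|\frac\xi\lambda\cdot h\Big|^{p-2}K(h),\quad s_2=\frac{1+\kappa}2.
\]
The phase $P=2$ is omitted if $\lambda=0$. When it is present, $1/2\le s_2<1$. By \eqref{J},
\begin{equation}\label{phases}
|A(h,t)|\,K(h)\simeq\sum_P\alpha_P|t|^{P-1}K_P(h),\qquad g(t)\simeq\sum_P\alpha_Pt^{P-1},\qquad\max_P\alpha_P\ge2^{2-p}.
\end{equation}
We also have $\iint_{\R^N}|\delta v|^PK_P\simeq[v]^P_{W^{s_P,P}(\R^N)}$. For $P=2$ this follows from Plancherel's theorem, since the symbol is continuous, positive away from the origin and homogeneous of degree $1+\kappa$.

Both spaces $W^{s_P,P}$ embed into $L^{\chi P}$, with $\chi:=1+s/N$. From now on, $m>1$ is fixed so close to $1$ that
\begin{equation}\label{m}
m<p'\qquad\mbox{and}\qquad m<(1-a)\,\chi,\qquad\mbox{where }a:=\frac{m-1}{p-1}.
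\end{equation}

\begin{prop}\label{prop:cacc}
There is $\eps_0>0$ such that the following holds if $u$ is normalized and $\eps\le\eps_0$. For $0<d\le1$,
\begin{equation}\label{diag}
\iint_{B_{1/2}}1_{\{|x-y|<d\}}\,|A(x-y,\delta w)|\,|x-y|\,K\le Cd^{1-s}.
\end{equation}
Moreover, let $Y(l,\rho):=\int_{B_\rho\cap\{w>l\}}g(1+w-l)^m$. For $l\ge0$, $k\ge1$ and $1/2\le\rho'<\rho\le3/4$,
\begin{equation}\label{cacc}
\alpha_P\,\big\|\min\{(w-l)_+,k\}\big\|^P_{W^{s_P,P}(B_{\rho'})}\le C\,k\,g(k)^a\,\frac{Y(l,\rho)+\eps}{(\rho-\rho')^{N+p}}.
\end{equation}
\end{prop}

\begin{proof}
Let $\psi(0)=0$ and $\psi'(t)=(1+|t|)^{-1}g(1+|t|)^{-a}$. Then $0<\psi'\le1$ and $|\psi|\le1/a$.

\smallskip\noindent{\bf Three general inequalities.}
Let $v\in W^{s,p}(B_1)$, $\rho\le1$ and $L\ge1$. Let $0\le\eta\le1$ be $L$-Lipschitz and vanish outside $B_{\rho-1/L}$. We put
\[
\bar v=1+\max\{|v(x)|,|v(y)|\},\qquad\bar\eta=\max\{\eta(x),\eta(y)\},
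\]
\[
\Gamma=|A(x-y,\delta v)|\,|\delta\psi(v)|\,K,\qquad\mathcal I=\iint_{B_\rho}\bar\eta^p\,\Gamma<\infty.
\]
For $0<t\le1$ we claim that
\begin{equation}\label{young}
|A(x-y,\delta v)|\,|x-y|\,K\le t\,\Gamma+C\,t^{1-p}g(\bar v)^m\,|x-y|^pK.
\end{equation}
This is clear if $|x-y|\le t|\delta\psi(v)|$. Otherwise $|\delta v|\le|x-y|\,\bar v\,g(\bar v)^a/t$, and \eqref{g} gives
\[
|A(x-y,\delta v)|\le C|x-y|^{p-1}g\big(\bar v\,g(\bar v)^a/t\big)\le C|x-y|^{p-1}t^{1-p}g(\bar v)^m.
\]

Let $\varphi=\eta^p(\psi(v)-b)$ with $|b|\le1/a$. Then $|\delta\varphi-\bar\eta^p\,\delta\psi(v)|\le CL\bar\eta^{p-1}|x-y|$. By \eqref{young} with $t=c\,\bar\eta/L$,
\begin{equation}\label{pointwise}
A(x-y,\delta v)\,\delta\varphi\,K\ge\tfrac12\,\bar\eta^p\,\Gamma-CL^pg(\bar v)^m|x-y|^pK.
\end{equation}
Note that $|h|^pK(h)$ is locally integrable.

Finally, suppose that $|\Phi'|\le\min\{1,H\psi'\}$ for a constant $H$. Then \eqref{phases} gives $\alpha_P|\delta\Phi(v)|^PK_P\le CH\Gamma$. By the Leibniz rule,
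\begin{equation}\label{norm}
\alpha_P\|\eta^p\Phi(v)\|^P_{W^{s_P,P}(\R^N)}\le CH\,\mathcal I+CL^p\alpha_P\int_{B_\rho}|\Phi(v)|^P.
\end{equation}
Take $\Phi=\psi$ and a phase with $\alpha_P\ge2^{2-p}$. Since $s_P\ge s/2$, we obtain
\begin{equation}\label{star}
\|\varphi\|_*\le C(L^p+\mathcal I).
\end{equation}

\smallskip\noindent{\bf Proof of \eqref{diag}.}
Take $v=w$, $\rho=1$, and a fixed cut-off $\eta=\eta_0\in C_0^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$. Choose $b$ so that $\int\varphi=0$. We use \eqref{weak} with $\varrho=1$, together with \eqref{gm}, \eqref{pointwise} and \eqref{star}. This gives $\mathcal I\le C+C\eps(1+\mathcal I)$. Hence $\mathcal I\le C$ if $\eps_0$ is small. Now \eqref{diag} follows from \eqref{young} with $t=d^{1-s}$.

Let $\varphi_0=\eta_0^p/\int\eta_0^p$. By \eqref{young} with $t=\bar\eta$, the bound on $\mathcal I$ also shows that the left-hand side of \eqref{weak} is bounded by $C$ for $\varphi=\varphi_0$. We may therefore drop the condition of zero mean, by subtracting $\varphi_0\int\varphi$ from $\varphi$. The result is
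\begin{equation}\label{weak2}
\iint_{B_1}A(x-y,\delta w)\,\delta\varphi\,K+\int T_1(x,w)\,\varphi\le C\|\varphi\|_{L^1}+C\eps\|\varphi\|_*.
\end{equation}

\smallskip\noindent{\bf Proof of \eqref{cacc}.}
Take $v=(w-l)_+$, $b=0$, $L=2/(\rho-\rho')$ and $\eta=1$ on $B_{\rho'}$. Write $Y=Y(l,\rho)$. Then $\varphi\ge0$ and $\|\varphi\|_{L^1}\le CY$. We estimate the left-hand side of \eqref{weak2} from below.

On $B_\rho\times B_\rho$, the monotonicity of $A$ gives $A(x-y,\delta w)\,\delta\varphi\ge A(x-y,\delta v)\,\delta\varphi$. Pairs with $v(x)=v(y)=0$ do not contribute. By \eqref{pointwise}, this part is at least $\mathcal I/2-CL^pY$.

If $\varphi(x)\ne0$ and $y\in B_1\setminus B_\rho$, then $w(x)>0$ and $|x-y|\ge1/L$. Thus $A(x-y,\delta w)K\ge-CL^{N+p}g(|w(y)|)$, and this part is at least $-CL^{N+p}Y$. At the same points $x$ we have $T_1(x,w)\ge T_1(x,0)\ge-C$.

Using \eqref{star} and decreasing $\eps_0$, we get $\mathcal I\le CL^{N+p}(Y+\eps)$. It remains to apply \eqref{norm} with $\Phi$ the truncation at height $k$ and $H=Ckg(k)^a$, observing that $\alpha_P\Phi(v)^P\le Ck\,g(v)$.
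\end{proof}

\subsection{Limit problems}
\begin{prop}\label{prop:limit}
Let $u_j$ be normalized, with $\eps_j\to0$. Assume one of the following:
\begin{itemize}
\item[(A)] $\xi_j\to\xi$. In this case let $P=p$, and let $A_\infty$ be the function $A$ associated with $\xi$.
\item[(B)] $\lambda_j\to\infty$ and $\xi_j/\lambda_j\to e$. In this case let $P=2$ and $A_\infty(h,t)=(p-1)|e\cdot h|^{p-2}t$.
\end{itemize}
Then there is $w\in W^{s_P,P}(B_{1/2})$, with $|w|\le C$, such that along a subsequence
\begin{equation}\label{strong}
\int_{B_{1/2}}g_j(|w_j-w|)^m\to0,\qquad\mbox{where }g_j:=g_{\lambda_j}/M_j.
\end{equation}
Moreover,
\begin{equation}\label{limiteq}
\iint_{B_{1/2}}A_\infty(x-y,\delta w)\,\delta\varphi\,K=\int G(x,w)\,\varphi\qquad\mbox{for }\varphi\in C_0^\infty(B_{3/8}).
\end{equation}
For $|t|\le\sup|w|$, the function $G(x,t)$ is bounded, $\nu$-H\"older in $x$ and Lipschitz in $t$, with constants $C$. In case {\rm(A)} it is also Lipschitz in $x$, with constant $C(1+|\xi|)$.
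\end{prop}

\begin{proof}
We omit $j$ for the moment. Let $Z=(Y(l,\rho)+\eps)/(\rho-\rho')^{N+p}$. By \eqref{cacc}, \eqref{phases} and the Sobolev inequality,
\[
|B_{\rho'}\cap\{w>l+k\}|\le\frac{CZ^\chi}{g(k)^{(1-a)\chi}}\quad(k\ge1),\qquad|B_{\rho'}\cap\{w>l+d\}|\le\frac{CZ^\chi}{d^{p\chi}}\quad(0<d\le1).
\]
We sum over dyadic $k$, using \eqref{m} and $g(k)\ge k$. This gives
\[
Y(l+d,\rho')\le Cd^{-p\chi}Z^\chi,\qquad Y(k,5/8)\le Ck^{m-(1-a)\chi}.
\]
For the second bound we took $l=0$ and used \eqref{gm}. Let
\[
Y_i=\limsup_{j\to\infty}\,Y^{(j)}\big(l_0+1-2^{-i},\,\tfrac12+2^{-i-3}\big),
\]
where $Y^{(j)}$ refers to $w_j$. The first bound gives $Y_{i+1}\le C^{i+1}Y_i^\chi$. The second makes $Y_0$ as small as we like, for $l_0=l_0(N,s,p,m)$ large. Hence $Y_i\to0$. The same argument applies to $-u_j$, and we obtain
\[
\int_{B_{1/2}\cap\{|w_j|>l_0+1\}}g_j(|w_j|)^m\to0.
\]
By \eqref{cacc} with $l=0$, the truncations of $w_j$ at $\pm(l_0+1)$ are bounded in $W^{s_P,P}(B_{1/2})$. So a subsequence of $w_j$ converges almost everywhere to some $w\in W^{s_P,P}(B_{1/2})$ with $|w|\le l_0+1$, and \eqref{strong} holds.

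We now pass to the limit in \eqref{weak}, with $\varrho=1/2$ and $\varphi$ smooth. The functions $A_j$ converge to $A_\infty$ locally uniformly. By Lemma \ref{lm:tail}, along a subsequence the funct$T_{1/2}$ associated with $u_j$ converge locally uniformly to a function $T$ with the same bounds. The contribution of $\{|x-y|<d\}$ is uniformly small, by \eqref{diag}. The remaining integrands are bounded in $L^m$, by \eqref{gm}, so Vitali's theorem applies. Therefore
\[
\varphi\mapsto\iint_{B_{1/2}}A_\infty(x-y,\delta w)\,\delta\varphi\,K+\int T(x,w)\,\varphi
\]
vanishes on functions of zero mean. It thus equals $c_0\int\varphi$ for a constant $c_0$, and $|c_0|\le C$ by \eqref{diag} and Fatou's lemma. We take $G=c_0-T$.
\end{proof}

We will use the following observation. If $w$ is extended by zero, or multiplied by a smooth cut-off function, then \eqref{limiteq} becomes an equation for the operator on the whole of $\R^N$, valid in a smaller ball. The new terms are integrals in $y$ over a region away from $x$. They are functions of $(x,w(x))$ with the same regularity as $G$.

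\begin{lm}[Nonlinear limit]\label{lm:A}
Let $Q\ge2$ and $(Q-1)\kappa<1$. In case {\rm(A)}, suppose that $|\xi|\le\lambda_0$. Then the excess of $v=\xi\cdot x+w$ satisfies
\[
\|E_m(\cdot,\theta)\|_{L^Q(B_{1/16})}\le C\,\theta^\beta\qquad\mbox{for }0<\theta\le1/32,
\]
where $C$ and $\beta>0$ depend on $N,s,p,m,Q,\lambda_0$.
\end{lm}

\begin{proof}
Constants in this proof also depend on $Q$ and $\lambda_0$. The principal value of $\int_{B_{1/2}}U_\xi K\,dy$ is a Lipschitz function of $x\in B_{3/8}$. So $v1_{B_{1/2}}$ has bounded fractional $p$-Laplacian in $B_{3/8}$. Fix $\gamma<\min\{1,sp/(p-1)\}$ so close to this value that
\begin{equation}\label{gamma}
\gamma(p-2)+2>sp\qquad\mbox{and}\qquad b:=\gamma+(Q-1)\big(\gamma(p-1)-sp\big)>0.
\end{equation}
This is possible, as the limit of $b$ is $sp/(p-1)$ for $\kappa\le0$ and $1-(Q-1)\kappa$ for $\kappa>0$. By Theorem \ref{teo:holder} {\it i)}, $\|v\|_{C^\gamma(B_{1/3})}\le C$.

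Multiply $v$ by a cut-off function supported in $B_{1/3}$ and equal to $1$ on $B_{1/4}$, and keep the same name. Now $v\in C^\gamma(\R^N)\cap W^{s,p}(\R^N)$, and $f_0:=(-\Delta_p)^sv$ satisfies $\|f_0\|_{C^\gamma(B_{1/5})}\le C$.

Let $|h|\le\theta$ and $D=v(\cdot+h)-v$, so that $|D|\le C\theta^\gamma$. We write
\[
W:=J(\delta v+\delta D)-J(\delta v)=\omega\,\delta D,\qquad\mbox{with }0\le\omega\le C\min\{1,|x-y|\}^{\gamma(p-2)}.
\]
Take $\eta\in C_0^\infty(B_{1/6})$ equal to $1$ on $B_{1/8}$. We subtract the equations of $v(\cdot+h)$ and $v$, and test with $\eta^2D$. Since $\delta D\,\delta(\eta^2D)=|\delta(\eta D)|^2-D(x)D(y)|\delta\eta|^2$, we get
\[
\iint_{B_{1/8}}\omega\,|\delta D|^2K\le C\theta^{2\gamma}\iint_{\R^N}\omega\,|\delta\eta|^2K+\int|f_0(\cdot+h)-f_0|\,\eta^2|D|\le C\theta^{2\gamma}.
\]
Here we used the first condition in \eqref{gamma}. For $|x-y|\le4\theta$ we have
\[
|W|^Q\le C\theta^{\gamma(p-1)(Q-2)+\gamma(p-2)}\,\omega\,|\delta D|^2\qquad\mbox{and}\qquad\theta^{-N}\le C\theta^{sp}K.
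\]
Let $\widetilde E(z,\theta)=\min_{\xi'\in\R^N}E_m(z,\theta;\xi')$. By Lemma \ref{lm:whitney}, Jensen's inequality and Fubini's theorem,
\[
\int_{B_{1/16}}\widetilde E(z,\theta)^Q\,dz\le C\theta^{-spQ-N}\fint_{B_\theta}\iint_{B_{1/8}}1_{\{|x-y|\le4\theta\}}|W|^Q\,dx\,dy\,dh\le C\theta^b.
\]
This proves the lemma if $\kappa\ge0$.

If $\kappa<0$, the slope must be removed. We compare the optimal slopes at the radii $2^i\theta\le1/32$ by Lemma \ref{lm:excess} {\it b)}. At the largest of these radii the slope is bounded. This gives
\[
E_m(z,\theta;0)\le C\theta^{-\kappa}+C\sum_{i\ge0,\ 2^i\theta\le1/32}2^{i\kappa}\,\widetilde E(z,2^i\theta).
\]
The lemma follows for any $\beta<\min\{b/Q,-\kappa\}$.
\end{proof}

\subsection{Improving Lemma}
The constant of Lemma \ref{lm:A} depends on the size of the slope. We treat large slopes separately, and show that they remain large at smaller scales.

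\begin{lm}[Large slopes]\label{lm:B}
There are $\Lambda\ge1$, $\eps_1>0$ and a negative power of two $\theta_0\le1/32$ with the following property. Let $u$ be $(M,\xi)$-controlled in $B_r(z)\Subset\Omega$, with
\[
|\xi|^{p-1}\ge\Lambda\,r^\kappa M\qquad\mbox{and}\qquad\mathcal D(z,r)\le\eps_1M.
\]
Then for every $z'\in B_{r/16}(z)$ there is $\xi'$ such that $u$ is $(M/2,\xi')$-controlled in $B_{\theta_0r}(z')$ and $|\xi'|^{p-1}\ge\Lambda\,(\theta_0r)^\kappa M/2$.
\end{lm}

\begin{proof}
The statement is empty if $\kappa<0$. Let $\kappa\ge0$. We fix $\theta_0$ so that $C_1\theta_0^\nu\le1/2$, where $C_1=C_1(N,s,p,m)$ is the constant found below. Suppose that for each $j$ the statement fails with $\Lambda=j$ and $\eps_1=1/j$. After normalization, a subsequence of the counterexamples $u_j$ falls in case (B).

We apply the first estimate of Theorem \ref{teo:holder} {\it ii)} to $w1_{B_{1/2}}$, and then the second to a smooth cut-off of $w$. This gives $\|w\|_{C^{1,\kappa+\nu}(B_{1/8})}\le C$. For $z'\in B_{1/16}$ let $\xi'_j=\xi_j+\nabla w(z')$. By \eqref{J},
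\begin{equation}\label{slopes}
|J(\xi_j')-J(\xi_j)|\le CM_j.
\end{equation}
For $\theta_0\le\rho\le1/16$, Lemma \ref{lm:excess} {\it c)}, Taylor's formula and \eqref{strong} show that the excess of $u_j$ satisfies
\[
E_m(z',\rho;\xi'_j)\le C\rho^{-sp}g_{\rho\lambda_j}(\rho^{1+\kappa+\nu})+o(M_j)\le C_1\rho^\nu M_j.
\]
This holds for large $j$, uniformly in $z'$ and $\rho$. For $\rho\ge1/16$ we have $B_\rho(z')\subset B_{16\rho}$. So Lemma \ref{lm:excess} and \eqref{slopes} give
\[
E(z',\rho;\xi'_j)\le CE(0,16\rho;\xi_j)+CM_j\le C_1\rho^\nu M_j.
\]
Hence $u_j$ is $(M_j/2,\xi'_j)$-controlled in $B_{\theta_0}(z')$. Also $|\xi'_j|^{p-1}\ge(j-C)M_j\ge j\,\theta_0^\kappa M_j/2$ for large $j$. This is a contradiction.
\end{proof}

\begin{prop}[Decay on average]\label{prop:decay}
Let $Q\ge2$ with $(Q-1)\kappa<1$, and let $\vartheta>0$. There are an integer $k\ge5$ and $\eps_2>0$, depending on $N,s,p,m,Q,\vartheta$, with the following property. If $u$ is $(M,\xi)$-controlled in $B_r(z)\Subset\Omega$ and $\mathcal D(z,r)\le\eps_2M$, then
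\[
\left(\fint_{B_{r/16}(z)}E_m(z',2^{-k}r)^Q\,dz'\right)^{\frac1Q}\le\vartheta\,M.
\]
\end{prop}

\begin{proof}
We take $2^{-k}=\theta_0^n$, with $n$ large.

Suppose first that $|\xi|^{p-1}\ge\Lambda r^\kappa M$, and let $\eps_2\le\eps_1(\theta_0^N/2)^n$. By \eqref{Dmon} we can apply Lemma \ref{lm:B} $n$ times. We move the center to $z'$ at the first step, and keep it fixed afterwards. We get $E_m(z',\theta_0^nr)\le2^{-n}M$, which is at most $\vartheta M$ for large $n$.

Suppose now that $|\xi|^{p-1}<\Lambda r^\kappa M$. After normalization, this means that $\lambda\le\lambda_0=\lambda_0(\Lambda,p)$. Increase $n$ until the bound of Lemma \ref{lm:A} for $\theta=\theta_0^n$ is at most $\vartheta|B_{1/16}|^{1/Q}/2$. If no $\eps_2$ works, we find a sequence of normalized counterexamples in case (A). By \eqref{strong} they converge to $v$ in $L^{m(p-1)}(B_{1/2})$. Thus their excesses $E_m(\cdot,\theta_0^n)$ converge to that of $v$, uniformly on $B_{1/16}$. Since $M_j\ge1$, this contradicts Lemma \ref{lm:A}.
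\end{proof}

\section{Proof of Theorems \ref{teo:main} and \ref{teo:measure}}\label{sec:proof}

All statements are local, so by translation and scaling we can assume that $B_1\Subset\Omega$. By H\"older's inequality we can also assume \eqref{m}. We write $f=(-\Delta_p)^su$ and $\mathcal N=\mathcal N(u)$. The choice $\xi=0$ shows that
\begin{equation}\label{top}
E(z,\rho)\le C\mathcal N\qquad\mbox{for }z\in B_1,\ \rho\ge1/8.
\end{equation}

\subsection{The general scheme}
For $n\ge0$ we set
\[
r_n=2^{-n-3},\qquad O_n=B_{1/2+r_n},\qquad e_n=E_m(\cdot,r_n)\,1_{O_n},\qquad d_n=\mathcal D(\cdot,r_n)\,1_{O_n}.
\]
The balls $O_n$ decrease, and $e_n\le C(n)\,\mathcal N$. Let $Q,\vartheta,k,\eps_2$ be as in Proposition \ref{prop:decay}. With $C$ independent of $\vartheta$, we define
\begin{equation}\label{bn}
b_n:=C\sum_{i=0}^n2^{-\nu(n-i)}e_i+C\,2^{-\nu n}\mathcal N\,1_{O_n}+\frac{d_n}{\eps_2}.
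\end{equation}
We may assume $\mathcal N>0$. By Lemma \ref{lm:control} and \eqref{top}, Proposition \ref{prop:decay} applies in $B_{r_n}(z)$ with $M=b_n(z)$, for every $z\in O_n$. If $z\notin O_n$, the ball $B_{r_n/16}(z)$ does not meet $O_{n+k}$. Therefore
\begin{equation}\label{scheme}
\left(\fint_{B_{r_n/16}(z)}e_{n+k}^Q\right)^{\frac1Q}\le b_n(z)\qquad\mbox{for every }z\in\R^N,\ n\ge0.
\end{equation}

\subsection{From the datum to the square function}
We prove \eqref{estimate}. By \eqref{range} and $\kappa<1$, we can choose $Q>\max\{2,q\}$ with $(Q-1)\kappa<1$. For functions $H_n\ge0$, Fubini's theorem, H\"older's inequality and \eqref{scheme} give
\[
\int e_{n+k}\,H_n=\int\Big(\fint_{B_{r_n/16}(z)}e_{n+k}\,H_n\Big)\,dz\le\int b_n\,\mathcal M_{Q'}H_n.
\]
Since $Q'<\min\{2,q'\}$, the operator $\mathcal M_{Q'}$ is bounded on $L^{q'}(\ell^2)$. By duality, for every $n_0$,
\[
\Big\|\Big(\sum_{n\le n_0}e_{n+k}^2\Big)^{\frac12}\Big\|_{L^q}\le C_q\,\vartheta\,\Big\|\Big(\sum_{n\le n_0}b_n^2\Big)^{\frac12}\Big\|_{L^q}.
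\]
Here we kept the factor $\vartheta$ provided by Proposition \ref{prop:decay}: that proposition gives \eqref{scheme}, and hence the preceding display, with $\vartheta\,b_n$ in place of $b_n$.

Let $\Sigma=\|(\sum_{n\le n_0}e_n^2)^{1/2}\|_{L^q}$, which is finite. We insert \eqref{bn}, and use Young's inequality for sums and Lemma \ref{lm:D} for $f1_{B_1}$. The terms $e_0,\dots,e_{k-1}$ are estimated by $\mathcal N$. We obtain
\[
\Sigma\le C_q\,\vartheta\,\Sigma+C_{q,\vartheta}\,\big(\mathcal N+\|f\|_{L^q(B_1)}\big).
\]
We choose $\vartheta=1/(2C_q)$, absorb the first term and let $n_0\to\infty$. On $B_{1/2}$ we have $(\mathcal Gu)^2\le C\sum_ne_n^2+C\mathcal N^2$. This proves \eqref{estimate}, and with it the direct implication in \eqref{iff}.

\subsection{From the square function to the datum}
Suppose that $\mathcal Gu\in L^q(B_1)$. Let $z\in B_{3/4}$ and $r\le1/8$, let $\xi$ realize $E(z,r)$, and put
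\[
E^*(z,r)=\sum_{i\ge0}2^{-i\nu}E(z,2^ir).
\]
We use Lemmas \ref{lm:control} and \ref{lm:tail} with $m=1$, and take $\varphi=\phi$ in \eqref{weak}. After scaling back, we get
\[
|f*\phi_r(z)|\le CE^*(z,r)+\frac C{r^{N+1}}\iint_{B_r(z)}|U-U_\xi|\,|x-y|\,K.
\]
Let $\rho_j=2^{1-j}r$. A pair with $\rho_{j+1}\le|x-y|<\rho_j$ lies in $B_{\rho_j}(z')$ whenever $z'$ is within distance $\rho_j/2$ of its midpoint. So the last term is at most
\[
C\sum_{j\ge0}2^{-j}\fint_{B_{2r}(z)}E(z',\rho_j;\xi)\,dz'.
\]
Let $\kappa_+=\max\{\kappa,0\}$. Comparing the optimal slopes at consecutive radii by Lemma \ref{lm:excess}, we find
\[
E(z',\rho_j;\xi)\le C\sum_{i=0}^j2^{(j-i)\kappa_+}E(z',\rho_i)+C\,2^{j\kappa_+}E^*(z,r).
\]
Since $\kappa_+<1$, it follows that
\[
|f*\phi_r(z)|\le CE^*(z,r)+C\sum_{i\ge0}2^{-i}\,\mathcal M\big[E(\cdot,2^{1-i}r)\,1_{B_1}\big](z).
\]
By \eqref{top} and the Fefferman--Stein inequality,
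\begin{equation}\label{LPf}
\Big(\int_0^{1/8}|f*\phi_r|^2\,\frac{dr}r\Big)^{\frac12}\in L^q(B_{3/4}).
\end{equation}
For $\varphi\in C_0^\infty(B_{1/2})$, Calder\'on's formula can be written as
\[
\varphi=\varphi*\Psi+\int_0^{1/8}\varphi*\phi_r*\phi_r\,\frac{dr}r,
\]
with convergence in $C_0^\infty(B_1)$. Here $\Psi$ is radial, smooth and supported in $\overline B_{1/8}$. The function $f*\Psi$ is bounded on $B_{1/2}$. So \eqref{LPf} and the Littlewood--Paley inequality in $L^{q'}$ give $|\langle f,\varphi\rangle|\le C(u)\|\varphi\|_{L^{q'}}$. Hence $f\in L^q(B_{1/2})$, which completes the proof of \eqref{iff}.

\subsection{Identification of the spaces}
Let $\gamma=sp/(p-1)$. Then $\gamma<1$ if $\kappa<0$, and $1\le\gamma<2$ if $\kappa\ge0$. By Lemma \ref{lm:excess} {\it c)},
\begin{equation}\label{oscu}
\big(r^{-\gamma}\osc_{p-1}u(z,r)\big)^{p-1}\le CE(z,r),
\end{equation}
and the two sides are comparable if $\kappa<0$. We apply Theorem \ref{teo:osc} with $b=p-1$, $P=q(p-1)$ and $\Theta=2(p-1)$. This gives \eqref{TL} and statement {\it i)}.

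Let now $\kappa>0$. Suppose first that $u\in W^{1,p-1}_{loc}(\Omega)$, and put $S=J(\nabla u)$. Let $B=B_r(z)\Subset\Omega$. By \eqref{J} and the convexity of $g_{|\xi|}$, for almost every pair in $B$
\[
|U-U_\xi|\le Cr^{p-1}\int_0^1\big|S(x+t(y-x))-J(\xi)\big|\,dt.
\]
Averaging and minimizing over $\xi$, we get $E(z,r)\le Cr^{-\kappa}\osc_1S(z,r)$, where the oscillation is taken with respect to constants. By Theorem \ref{teo:osc}, $S\in H^{\kappa,q}_{loc}$ implies $\mathcal Gu\in L^q_{loc}$.

For the converse, assume for the moment only \eqref{L1}. Take a mollifier $\sigma\in C_0^\infty(B_1)$ and set $S_r=J(\nabla(u*\sigma_r))$. For any $\xi$, with $w=u-\xi\cdot x$, we have
\[
r\,|\nabla(u*\sigma_r)(z)-\xi|\le C\fint_B|w-w_B|.
\]
So \eqref{J}, Jensen's inequality and Lemma \ref{lm:excess} {\it c)} give $|S_r(z)-J(\xi)|\le Cr^\kappa E(z,r;\xi)$. In particular,
\[
|S_{r/2}(z)-S_r(z)|\le Cr^\kappa E(z,r),\qquad|S_r(z')-S_r(z)|\le Cr^\kappa E(z,2r)\quad\mbox{for }z'\in B.
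\]
By \eqref{L1}, $S_{2^{-i}r}$ is a Cauchy sequence in $L^1_{loc}(\Omega)$. By \eqref{J}, $\nabla(u*\sigma_{2^{-i}r})$ is then a Cauchy sequence in $L^{p-1}_{loc}(\Omega)$. Thus $u\in W^{1,p-1}_{loc}(\Omega)$, and $S=J(\nabla u)$ satisfies
\begin{equation}\label{oscS}
r^{-\kappa}\osc_1S(z,r)\le CE(z,2r)+C\sum_{i\ge0}2^{-i\kappa}\fint_{B_r(z)}E(z',2^{-i}r)\,dz'.
\end{equation}
If $\mathcal Gu\in L^q_{loc}(\Omega)$, then \eqref{L1} holds, because $E(z,r)\le C\mathcal Gu(z)$ for $r\le1/2$. Now \eqref{oscS}, the Fefferman--Stein inequality and Theorem \ref{teo:osc} give $S\in H^{\kappa,q}_{loc}(\Omega)$. This proves {\it ii)} and concludes the proof of Theorem \ref{teo:main}.\qed

\subsection{Measure data}
Suppose that $u\in\mathcal X(\Omega)$ and that $f$ is a measure. Then $\mathcal D(z,r)\le r^{-N}|f|(B_r(z))$, and so $\|d_n\|_{L^1}\le C|f|(B_1)$. We take $Q=2$ and integrate \eqref{scheme} in $z$, again with the factor $\vartheta$ on its right-hand side. This gives
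\[
\|e_{n+k}\|_{L^1}\le\vartheta\,\|b_n\|_{L^1}\le C\vartheta\,\max_{i\le n}\|e_i\|_{L^1}+C_\vartheta\,\big(\mathcal N+|f|(B_1)\big).
\]
We choose $\vartheta=1/(2C)$. Induction on $n$ and \eqref{top} then yield
\[
\sup_{0<r<1}\int_{B_{1/2}}E(z,r)\,dz\le C\,\big(\mathcal N+|f|(B_1)\big).
\]
We apply this estimate to the functions $u_j$ of Theorem \ref{teo:measure}. By Vitali's theorem they converge to $u$ in $L^{p-1}(B_1)$. So their excesses converge to that of $u$ for $z\in B_{1/2}$ and $r\le1/8$. Fatou's lemma and \eqref{top} give \eqref{L1}. The other claims follow from \eqref{oscu}, \eqref{oscS} and Theorem \ref{teo:osc}.\qed

\appendix

\section{Proof of Lemma \ref{lm:whitney}}\label{sec:whitney}

By scaling we take $z=0$ and $r=1$. We set
\[
Z(x,y,h)=|u(x+h)-u(y+h)-u(x)+u(y)|,\qquad W(x,y,h)=|U(x+h,y+h)-U(x,y)|,
\]
so that $W\simeq g_{|\delta u|}(Z)$. We write $\langle\,\cdot\,\rangle$ for the mean over $(x,y,h)\in B_2\times B_2\times B_1$.

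Let $\sigma\in C_0^\infty(B_{1/3})$ be a mollifier, and let
\[
\widetilde u=u*\sigma*\sigma*\sigma,\qquad\xi=\nabla\widetilde u(0),\qquad w=u-\xi\cdot x.
\]
We have $\partial_{ij}\widetilde u=\sigma*\partial_i\sigma*\partial_j\sigma*u$, and both $\partial_i\sigma$ and $\partial_j\sigma$ have zero mean. So $\partial_{ij}\widetilde u$ is a superposition of second differences of $u$, and $|D^2\widetilde u|\le C\langle Z\rangle$ in $B_1$. Hence, for $x,y\in B_1$,
\[
|\delta w|\le|\delta(u-\widetilde u)|+C\langle Z\rangle\le C\fint_{B_1}Z(x,y,h)\,dh+C\langle Z\rangle.
\]
By Jensen's inequality,
\[
E_m(0,1;\xi)^m\le C\,\langle g_{|\xi|}(Z)^m\rangle\qquad\mbox{and}\qquad\fint_{B_1}|w-w_{B_1}|\le C\langle Z\rangle.
\]
It remains to show that $\langle g_{|\xi|}(Z)^m\rangle\le C\langle W^m\rangle$. Let $c_0=c_0(N)>0$ be small.

If $\langle Z\rangle\ge c_0|\xi|$, then
\[
\langle g_{|\xi|}(Z)^m\rangle\le C|\xi|^{m(p-1)}+C\langle Z^{m(p-1)}\rangle\le C\langle Z^{m(p-1)}\rangle\le C\langle W^m\rangle.
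\]

If $\langle Z\rangle<c_0|\xi|$, then $|w-w_{B_1}|\le c_N|\xi|/2$ outside a subset of $B_1$ of measure $|B_1|/8$. Together with \eqref{slab}, this gives
\[
|\{y'\in B_1:|u(y')-t|\le c_N|\xi|/2\}|\le|B_1|/4\qquad\mbox{for every }t\in\R.
\]
So, given $x,y\in B_2$, at least half of the points $y'\in B_1$ are such that $u(y')$ differs from both $u(x)$ and $u(y)$ by more than $c_N|\xi|/2$. Since $Z(x,y,h)\le Z(x,y',h)+Z(y,y',h)$, for these points
\[
g_{|\xi|}(Z(x,y,h))\le C\,W(x,y',h)+C\,W(y,y',h).
\]
We raise this to the power $m$ and average over $y',x,y,h$.\qed

\end{document}
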